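\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{microtype}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Win}{\mathcal U}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Pois}{Pois}
\DeclareMathOperator{\Res}{Res}

\title{A Sublogarithmic Approximation for Stochastic Scheduling\\ with Arbitrary Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\thispagestyle{empty}

\begin{abstract}
\normalsize
We consider $N$ weighted jobs with independent random processing times, to be run without preemption on $m$ identical machines so as to minimize the expected weighted sum of completion times.
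A processing time is learned only when the job completes.
For every $m\ge2$ and for arbitrary distributions, we give a polynomial-time policy whose cost is within a factor $(\log N)^{1/m+o(1)}$ of the optimal adaptive policy.
The ratio is $(\log N)^{1/2+o(1)}$ on two machines and $(\log N)^{o(1)}$ whenever $m\to\infty$.
Earlier guarantees for general distributions grow with the coefficient of variation or, for unit weights, are $O(\log^2N+m\log N)$.
No policy that fixes the job order in advance can match the new ratio, since such policies lose $\Omega(\log N)$ on two machines.
Our policy treats the jobs that are currently running as evidence about the time scale at which all machines may become blocked.
It keeps a multiplicative weight for each scale and holds back the jobs that are dangerous for the heavy scales.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

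In stochastic scheduling, processing times are random variables with known distributions, and each value is learned only when its job completes.
We study the central min-sum problem of this model.
Weighted jobs have to run without preemption on identical machines, and we look for a \emph{policy} that minimizes the expected weighted sum of completion times.
A policy is compared with the best adaptive policy, which faces the same uncertainty~\cite{MRW84}.
On one machine it is optimal to start the jobs in non-increasing order of weight divided by expected processing time (WSEPT)~\cite{Rot66}.
With deterministic processing times there is an approximation scheme for any number of machines~\cite{SW00}.

With random processing times and several machines, most guarantees depend on a bound $\Delta$ on the squared coefficient of variation~\cite{MSU99,SSU16,JS18}.
The best of them is the ratio $O(\sqrt\Delta)$ that von Aspern, Schulz, and Vairo~\cite{ASV26} recently proved for WSEPT.
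They name distribution-independent guarantees for weighted jobs as a major open question.
For unit weights, Im, Moseley, and Pruhs~\cite{IMP15} obtained the ratio $O(\log^2N+m\log N)$ for $N$ jobs on $m$ machines.
Later progress concerns Bernoulli jobs, whose processing time is either $0$ or a known value~\cite{EFMM19,GMZ23,AHSU25}.
It culminated in the quasi-polynomial-time approximation scheme of Hwang~\cite{Hwa26} for Bernoulli jobs of unit weight.
Computing the optimal cost exactly is \#P-hard~\cite{MPUZ26,Hwa26}.

WSEPT and the policy of~\cite{IMP15} are \emph{list policies}: they fix the order of the jobs before anything is observed.
Hwang~\cite[Theorem~1.5]{Hwa26} showed that there are instances on two machines on which every list policy costs $\Omega(\log N)$ times the optimum.
To get below this barrier, a policy must reorder the jobs as it goes.
A Bernoulli job reveals its processing time when it starts, which tells the policy how to reorder.
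A general job does not, and the policy cannot tell whether a running job will finish soon or block its machine for a very long time.

\subsection{Our results}

We write $\OPT$ for the expected cost of an optimal adaptive policy.
Our main result passes the logarithmic barrier for arbitrary weights and distributions.

\begin{theorem}\label{thm:main}
For every instance with $m\ge2$ machines, there is a randomized non-idling policy that makes each decision in polynomial time and has expected cost at most
\[
  (\log N)^{1/m}\cdot 2^{O(\sqrt{\log\log N\cdot\log\log\log N})}\cdot\OPT .
\]
The constant in the exponent is absolute.
\end{theorem}

The second factor is $(\log N)^{o(1)}$.
So the ratio is at most $(\log N)^{1/2+o(1)}$ for every $m$, and it drops below any given power of $\log N$ once $m$ exceeds a constant.
In contrast, the bound of~\cite{IMP15} grows linearly with~$m$.
At both ends of the range of $m$ the second factor can be improved.

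\begin{theorem}\label{thm:ends}
The same policy has ratio at most $(\log N)^{1/m}(\log\log N)^{O(m)}$.
If $m\ge C\log^3N$ for a suitable constant $C$, it is deterministic and has ratio $(\log\log N)^{O(1)}$.
\end{theorem}

In particular, the ratio on two machines is $\sqrt{\log N}\,(\log\log N)^{O(1)}$.
We do not obtain a constant factor, and we have not optimized the constants in the proofs.

\subsection{Techniques}

\paragraph{One lower bound for each time scale.}
Fix a time scale $u$ and call a job a \emph{hit} if its processing time exceeds~$u$.
After $m$ hits have started, no job can start until time~$u$.
A policy that cares only about this scale should therefore keep for the end the jobs that are most likely to be hits, relative to their weight.
This order gives every job a \emph{rank} for~$u$, where a small rank means a dangerous job.
Comparing the hits with a Poisson process gives a lower bound on every adaptive policy in terms of these ranks (Lemma~\ref{lem:block}).

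The difficulty is that $\Theta(\log N)$ scales matter at once, and each has its own dangerous jobs.
One can hold back the dangerous jobs of all scales together.
This is the subset selection of Gupta, Moseley, and Zhou~\cite{GMZ23}, and the idea of weighing the probability of being long against the expected size goes back to~\cite{IMP15}.
But then each scale receives only a $1/\log N$ share of the weight that is held back, and the ratio loses the same factor.

\paragraph{Running jobs as evidence.}
We let the shares depend on the running jobs, in the style of multiplicative weights~\cite{LW94,AHK12}.
Every scale has weight $1$ while no job is running.
A running job multiplies the weight of each scale by a factor that grows with how dangerous the job is for that scale.
The policy starts only jobs that keep the sum of the weights $O(\log N)$, and most jobs do.
A job's factors disappear when it completes, so the policy never has to decide whether a running job is a hit.

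Now suppose that $m$ hits for $u$ block all machines.
They run simultaneously, so the product of their factors for $u$ is $O(\log N)$.
Their geometric mean is then $O((\log N)^{1/m})$, and this is the source of the exponent.
The adaptive rule of~\cite{Hwa26} also reorders jobs in response to long jobs, but it reads their realized sizes, whereas ours uses only their distributions.

\paragraph{Many running jobs.}
To bound the sum of the weights, the factors must be damped.
Damping all of them equally would cost a factor~$m$.
Instead, a running job that has $p-1$ older running jobs is damped by $m-p+1$, which costs only a harmonic sum (Lemma~\ref{lem:evidence}).
A dangerous hit is then damped strongly only if many hits follow it.
The policy also freezes about half of the remaining weight at random.
If many hits follow, some of them stay frozen, and these make up for the dangerous hits that were started (Lemma~\ref{lem:depth}).
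When $m$ is larger than about $\log^3N$, no evidence is needed, because $O(\log\log N)$ job orders serve all scales.

\paragraph{Short jobs.}
A machine that is not blocked can still be occupied by many short jobs.
We treat their volume as an additional Poisson number of hits.
A convexity property of Poisson tails charges these either to blocking at a smaller scale or to a volume bound that accounts for the blocked machines (Lemmas~\ref{lem:bench} and~\ref{lem:charge}).

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the model, the ranks, and two lemmas on Poisson variables.
Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:policy} defines the policy.
Section~\ref{sec:stalls} reduces its cost to the probabilities of events that we call stalls.
Sections~\ref{sec:few} and~\ref{sec:many} bound these probabilities for few and for many machines, and Section~\ref{sec:final} completes the proofs of both theorems.
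Section~\ref{sec:open} lists open problems.

\section{Model and preliminaries}\label{sec:prelim}

\paragraph{Jobs and policies.}
The set $J$ consists of $N$ jobs.
Job $j$ has a weight $w_j>0$ and a random processing time $X_j\ge0$, which we call its \emph{size}.
The sizes are independent and have finite means.
We write $w(Y)=\sum_{j\in Y}w_j$ and $P=\sum_jw_j\E[X_j]$.

A policy starts the jobs one at a time, each on a free machine, and a job of size $0$ completes at once.
At any moment the policy knows the sizes of the completed jobs and the start times of the running jobs.
It may toss coins and leave machines idle.
Let $S_j$ and $C_j=S_j+X_j$ be the start and completion time of~$j$.
We use two consequences of the model.
The next job to be started is determined by the coins and the sizes of the jobs started before it, and the event $S_j\le t$ is independent of~$X_j$.
The cost of a policy is
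\[
  \sum_jw_j\E[C_j]=P+\sum_jw_j\E[S_j].
\]
For the running time, each distribution is given as a list of values and probabilities, and arithmetic operations, comparisons, square roots and logarithms count as single steps.

We fix an arbitrary policy $\Pi^*$ of finite cost and write $\OPT$ for its cost.
All bounds hold for every choice of $\Pi^*$, and hence for the infimum.
Let $U(t)$ be the total weight of the jobs with $C_j>t$ under~$\Pi^*$, and let $\bar U(t)=\E[U(t)]$.
Then
\[
  P\le\OPT=\int_0^\infty\bar U(t)\,dt .
\]

\paragraph{Parameters.}
The cases $m\ge N$ and $P=0$ are trivial.
In WSEPT order, $w_j\E[X_i]\le w_i\E[X_j]$ for $i\le j$, so $w_j\E[X_i]\le\frac12(w_i\E[X_i]+w_j\E[X_j])$ and WSEPT costs at most $NP$.
We may therefore assume that $N$ exceeds a large absolute constant, and we use this without further mention.
The letter $C$ denotes absolute constants, and $\log$ has base~$2$.
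Set
\[
  d=\lceil13\log N\rceil+1,\qquad n=\lceil\log 2d\rceil,\qquad \Lambda=2^{\lceil4\log n\rceil},\qquad D=4^n,\qquad L=2^{25}\Lambda .
\]
Thus $n=\log\log N+O(1)$, $n^4\le\Lambda<2n^4$ and $D\ge4d^2$.
A \emph{scale} is a time and a \emph{level} is a weight that is a power of two, with an arbitrary integer exponent.

\paragraph{Hazards and ranks.}
For $u>0$, job $j$ is a \emph{hit for $u$} if $X_j>u$.
Its \emph{hazard} and its \emph{volume} are
\[
  h_j(u)=-\ln\Pr[X_j\le u]\in[0,\infty],\qquad v_j(u)=\E[X_j\mid X_j\le u],
\]
where $v_j(u)=0$ if $\Pr[X_j\le u]=0$.
For a set $Y$ of jobs, $h(Y,u)$ and $v(Y,u)$ are the corresponding sums.
A job is a hit with probability $1-e^{-h_j(u)}$.
So the number of hits in $Y$ is stochastically dominated by a Poisson variable $\Pois(h(Y,u))$, independently for disjoint sets.

Given numbers $a_j\ge0$ and a level $\omega$, list the jobs with $w_j\le\omega$ in non-increasing order of $a_j/w_j$.
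The \emph{greedy set} for $a$ and $\omega$ is the shortest prefix of weight at least $\omega$, or the whole list if there is no such prefix.
Its weight is less than $2\omega$.
The \emph{rank} $r_u(j)$ is the smallest level $\omega$ such that $j$ lies in the greedy set for $h(u)$ and~$\omega$.
Let
\[
  R(u,\omega)=\{j:r_u(j)\le\omega\},\qquad H(u,\omega)=h\bigl(J\setminus R(u,\omega),u\bigr).
\]

\begin{lemma}\label{lem:rank}
\begin{enumerate}[(a)]
\item $r_u(j)\ge w_j$. The jobs of rank $\omega$ weigh less than $2\omega$, and $w(R(u,\omega))<4\omega$.
\item $H(u,\omega)\le h(J\setminus Y,u)$ for every set $Y$ with $w(Y)\le\omega$.
\item $H(u,\omega)$ is non-increasing in $\omega$, and $H(t,\omega')\ge H(u,\omega)$ if $t\le u$ and $\omega'\le\omega/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(a) is immediate.
For~(b), let $G\subseteq R(u,\omega)$ be the greedy set.
All jobs of $Y$ occur in its list.
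Either $Y\subseteq G$, or $w(G\setminus Y)\ge w(Y\setminus G)$ and the jobs of $G\setminus Y$ precede those of $Y\setminus G$.
In both cases $h(G\setminus Y,u)\ge h(Y\setminus G,u)$, which gives~(b).
For~(c), apply~(b) to $Y=R(t,\omega')$ and use $h_j(t)\ge h_j(u)$.
\end{proof}

\paragraph{Poisson tails.}
Let $Q(z)=\Pr[\Pois(z)\ge m]$, with $Q(\infty)=1$.
We use the standard fact that $\Pr[\Pois(z)\ge k]\ge1/2$ for integers $k\le z$.

\begin{lemma}\label{lem:tail}
Let $m\ge2$ and $z\ge0$.
\begin{enumerate}[(a)]
\item $Q$ is non-decreasing and $1$-Lipschitz. If $z\ge m-\frac43\sqrt m$ then $Q(z)\ge1/C$, and if $z\le m$ then $Q(z)\le e^{-(m-z)^2/(2m)}$.
\item If $0\le y\le(m-z)/4$ and $0<\theta\le1/8$, then $Q(z+\theta y)\le C\,Q(z)+C\,\theta^{1.4}Q(z+y)$.
\item If $m\ge d^3$ and $0\le y\le\sqrt m/d$, then $Q(z+y)\le C\,Q(z)+N^{-14}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q'(z)=\Pr[\Pois(z)=m-1]\in[0,1]$.
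The value $Q(m-\frac43\sqrt m)$ is positive for each $m\ge2$ and has a positive limit by the central limit theorem.
The last claim of~(a) is the Chernoff bound.

Let $\kappa=m-z$.
By~(a), parts (b) and (c) are trivial unless $\kappa\ge\frac43\sqrt m$, and by continuity we may assume $z>0$.
Differentiating term by term gives
\[
  \frac{Q'(\zeta)}{Q(\zeta)}=\frac{\E[\Pois(\zeta)\mid\Pois(\zeta)\ge m]-\zeta}{\zeta}.
\]
For $\zeta<m$, the Poisson probabilities beyond $m$ decay at least geometrically with ratio $\zeta/m$.
So the conditional expectation lies between $m$ and $m+m/(m-\zeta)$.
For $z\le\zeta\le z+\kappa/4$ we have $3\kappa/4\le m-\zeta\le\kappa$ and $m/(m-\zeta)\le\kappa$.
Hence
\begin{equation}\label{eq:logder}
  \frac{3\kappa}{4\zeta}\le\frac{Q'(\zeta)}{Q(\zeta)}\le\frac{2\kappa}{\zeta}.
\end{equation}

For~(b), let $s=\theta y/z$.
If $\kappa s\le2$, then~\eqref{eq:logder} gives $Q(z+\theta y)\le(1+s)^{2\kappa}Q(z)\le e^4Q(z)$.
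Otherwise we use
\[
  \frac{Q(z+y)}{Q(z+\theta y)}\ge\Bigl(\frac{1+s/\theta}{1+s}\Bigr)^{3\kappa/4}.
\]
If $s\ge1$, the base is at least $1/(4\theta)$ and the exponent is at least $\sqrt m>1.4$.
If $s<1$, the base is at least $1+s/(4\theta)\ge(4\theta)^{-s}$, and $3\kappa s/4>1.4$.
In both cases the ratio is at least $(4\theta)^{-1.4}$.

For~(c), if $\kappa\ge2d\sqrt m$ then $Q(z+y)\le e^{-d^2/2}\le N^{-14}$.
Otherwise $z\ge m/2$ and $y\le\kappa/4$, so~\eqref{eq:logder} gives $Q(z+y)\le e^{2\kappa y/z}Q(z)\le e^8Q(z)$.
\end{proof}

The next lemma is where the exponent $1/m$ enters the analysis.

\begin{lemma}\label{lem:select}
Let $a,q$ be positive integers with $aq\le n$.
For $0\le i\le q$, suppose there are $Z_i$ points of class~$i$, where the $Z_i$ are independent Poisson variables.
Let $z_i=\E[Z_0+\dots+Z_i]$ and $B=\max_i2^{-ai}Q(z_i)$.
The probability that there are $m$ points whose classes sum to at most $q$ is at most
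\[
  4\cdot2^{n/m}\,(8n^2)^{\min\{m,q\}}\,B .
\]
\end{lemma}

\begin{proof}
The claim is trivial for $z_0=\infty$, and by continuity we may assume $z_0>0$.
The event $Z_0\ge m$ has probability at most~$B$.
If $Z_0=m-k$ with $k\ge1$ and the $m$ points exist, then there are $k$ points of positive classes $i_1,\dots,i_k$ with $\sum_li_l\le q$.
In particular $k\le\min\{m,q\}$, so there are at most $(2n)^{\min\{m,q\}}$ such multisets of classes.
Fix one of them.

Let $y_i=\min\{1,z_i-z_0\}$.
Since $\Pr[Z_i\ge l]\le y_i^l$ and $\Pr[Z_0=m-k]\le(m/z_0)^kQ(z_0)$, the fixed multiset occurs together with $Z_0=m-k$ with probability at most
\[
  Q(z_0)\prod_{l=1}^k\frac{m\,y_{i_l}}{z_0}.
\]
Let $\varphi=B/Q(z_0)\ge1$ and $\psi_i=e\,2^{ai}\varphi$.
Comparing the series for $Q$ term by term gives
\[
  (1+y_i/z_0)^m\le e^{y_i}\,Q(z_0+y_i)/Q(z_0)\le\psi_i .
\]
So $my_i/z_0\le m(\psi_i^{1/m}-1)\le\psi_i^{1/m}\min\{m,\ln\psi_i\}$, and the probability is at most
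\[
  e\,2^{n/m}B\cdot\varphi^{k/m-1}\min\{m,\,1+n+\ln\varphi\}^k .
\]
The last two factors together are at most $(4n)^k$.
For $k>m/2$ this follows from $m<2k\le2n$.
For $k\le m/2$ it follows from $\varphi^{k/m-1}\le\varphi^{-1/2}$ and $1+n+\ln\varphi\le(1+n+2k)\varphi^{1/(2k)}$.
Summing over the multisets proves the lemma.
\end{proof}

\section{Two lower bounds}\label{sec:lower}

The first bound expresses that $m$ hits block all machines.

\begin{lemma}\label{lem:block}
For every scale $u$ and level $\omega$, the probability $\Pr[U(u)>\omega]$ is at least $Q(H(u,\omega))$.
It is also at least the probability that some job with $w_j>\omega$ is a hit for~$u$.
\end{lemma}

\begin{proof}
A hit is never complete at time $u$, which gives the second claim.

Consider any rule that picks distinct jobs one at a time, depending on coins and on the sizes of the jobs picked earlier.
Let $f(k,z)=\Pr[\Pois(z)<k]$.
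We claim that for $k\ge0$ and $z>0$, the non-hits picked before the $k$-th hit have total hazard at least $z$ with probability at most $f(k,z)$.
This is clear if $k=0$ or if there are no jobs.
Otherwise fix the coins, and let the first job have hazard~$h$.
By induction on the number of jobs, the probability is at most
\[
  e^{-h}f\bigl(k,(z-h)_+\bigr)+(1-e^{-h})f(k-1,z).
\]
This is at most $f(k,z)$.
Indeed, a Poisson process of rate $1$ has no point in $[0,h]$ with probability $e^{-h}$, and then it has $\Pois((z-h)_+)$ points in $[0,z]$.
Given that it has a point in $[0,h]$, its number of points in $[0,z]$ is dominated by $1+\Pois(z)$.

Apply the claim to the order in which $\Pi^*$ starts the jobs.
After $m$ hits have started, all machines are occupied beyond time~$u$.
So the jobs completed by time $u$ are non-hits that precede the $m$-th hit.
If $U(u)\le\omega$, their total hazard is at least $H(u,\omega)$ by Lemma~\ref{lem:rank}(b).
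Hence $\Pr[U(u)\le\omega]\le1-Q(H(u,\omega))$.
\end{proof}

The second bound concerns short jobs, which can use only the machines that are not blocked.
For a scale $t$ and a level $\omega$, let
\[
  k(t,\omega)=\max\{1,\,m-H(4t,\omega)\}.
\]
The pair $(t,\omega)$ is \emph{saturated} if there is a set $M$ with $w(M)\le D^3\omega$ such that
\[
  v(M\setminus Y,t)\ge64\,t\,k(t,\omega)\qquad\text{for every set $Y$ with }w(Y)\le\omega .
\]
We combine both bounds in the quantity
\[
  b(t,\omega)=\Pr[U(t)>\omega]+\mathbf 1[(t,\omega)\text{ is saturated}].
\]

\begin{lemma}\label{lem:bench}
$\sum_{t,\omega}t\,\omega\,b(t,\omega)\le Cn\cdot\OPT$, where the sum is over all scales and levels.
\end{lemma}

\begin{proof}
The levels below $U(t)$ sum to at most $2U(t)$, and $t\,\bar U(t)\le2\int_{t/2}^t\bar U$.
Hence
\begin{equation}\label{eq:layer}
  \sum_{t,\omega}t\,\omega\Pr[U(t)>\omega]\le4\,\OPT .
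\end{equation}
Finitely many levels $\omega$ have a saturated scale, and each of them has a largest one, because $v_j(t)\le\E[X_j]$.
Call it $T_\omega$, and let $M_\omega$ be a corresponding set.
It remains to bound $\sum_\omega\omega T_\omega$.
By~\eqref{eq:layer}, the levels with $\Pr[U(T_\omega)>\omega/8]\ge1/2$ contribute at most $64\,\OPT$.
Fix one of the other levels and write $T=T_\omega$ and $k=k(T,\omega)$.

\emph{Removing weight frees few machines.}
We claim that every set $Y$ satisfies
\begin{equation}\label{eq:concave}
  h(J\setminus Y,4T)\ge m-k\bigl(2+4w(Y)/\omega\bigr).
\end{equation}
All hazards in this step are for the scale $4T$.
Let $Y_0=R(4T,\omega/8)$, which weighs less than $\omega/2$.
Since $\Pr[U(4T)>\omega/8]<1/2$, Lemma~\ref{lem:block} gives $m-k\le h(J\setminus Y_0)<m$.
It also shows that every job heavier than $\omega/4$ has hazard at most $\ln2\le k$.
If $w(Y')\le\omega/2$, then $h(Y'\setminus Y_0)\le m-H(4T,\omega)\le k$ by Lemma~\ref{lem:rank}(b).
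The set $Y$ can be split into at most $1+4w(Y)/\omega$ parts, each of which is a single job heavier than $\omega/4$ or has weight at most $\omega/2$.
Subtracting their hazards from $h(J\setminus Y_0)$ gives~\eqref{eq:concave}.

\emph{The number of short jobs.}
A job running at time $s$ under $\Pi^*$ is \emph{short at $s$} if $X_j\le2s$.
Let $B(s)$ be the expected number of such jobs.
The jobs with $S_j\le s$ and $X_j>2s$ are all running at time~$s$.
Since $1-p\ge-p\ln p$, their expected number is
\[
  \sum_j\Pr[S_j\le s]\Pr[X_j>2s]\ge\sum_jh_j(2s)\Pr[S_j\le s,\,X_j\le2s]\ge\sum_jh_j(2s)\Pr[C_j\le s],
\]
where terms of probability zero are omitted.
For $s\le2T$ we have $h_j(2s)\ge h_j(4T)$.
Applying~\eqref{eq:concave} to the set of jobs that are incomplete at time $s$ gives
\begin{equation}\label{eq:short}
  B(s)\le k\bigl(2+4\bar U(s)/\omega\bigr)\qquad(s\le2T).
\end{equation}

\emph{The work on $M_\omega$.}
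Obtain $M'_\omega$ from $M_\omega$ by deleting all sets $M_{\omega'}$ with $\omega'\le\omega/(8D^3)$.
This deletes weight at most $\omega/4$, and every job lies in at most $\log(8D^3)=6n+3$ of the sets $M'_\omega$.
Let $B_\omega(s)$ be the contribution of $M'_\omega$ to $B(s)$.
A job with $S_j\le T$ and $X_j\le T$ completes by time $2T$ and is short during the second half of its processing.
Hence
\[
  2\int_0^{2T}B_\omega(s)\,ds\ge\sum_{j\in M'_\omega}v_j(T)\Pr[S_j\le T,\,X_j\le T]\ge\E\Bigl[\sum_{j\in M'_\omega}v_j(T)\,\mathbf 1[C_j\le T]\Bigr]\ge32\,Tk .
\]
The last step uses saturation and $\Pr[U(T)\le\omega/8]\ge1/2$.
By~\eqref{eq:short}, the times with $\bar U(s)\le\omega/2$ contribute at most $8Tk$ to the integral.
So the other times contribute at least $8Tk$, and at those times $B(s)\le8k\bar U(s)/\omega$.
Therefore, with $0/0=0$,
\[
  \int_0^\infty\frac{B_\omega(s)}{B(s)}\,\bar U(s)\,ds\ge\omega T .
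\]
Since $\sum_\omega B_\omega(s)\le(6n+3)B(s)$, these levels contribute at most $(6n+3)\,\OPT$.
\end{proof}

\section{The policy}\label{sec:policy}

Whenever a machine is free and jobs remain, the policy \emph{holds} some of the unstarted jobs and starts the unstarted job of smallest index that is not held.
If the unstarted jobs weigh $A$ just before the decision, the \emph{level of the decision} is the level $W$ with $W<A\le2W$.
In the context of a level $W$ we always write $\lambda=W/\Lambda$.
The \emph{window} of $W$ is the set of scales
\[
  \Win(W)=\{u:N^{-3}P\le uW\le N^{10}P\},
\]
which has at most $d$ elements.

Let $M(u,W)$ be the greedy set for the volumes $v(u)$ and the level~$\lambda$.
If it weighs at least $\lambda$, let $\rho(u,W)$ be the ratio $v_j(u)/w_j$ of its last job, and otherwise let $\rho(u,W)=0$.
Every job outside $M(u,W)$ with $w_j\le\lambda$ has $v_j(u)\le\rho(u,W)\,w_j$.
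Put
\[
  x(u,W)=2^{-17}\lambda\,\rho(u,W)/u .
\]

\paragraph{Boosts and scores.}
At level $W$, the \emph{boost} of job $j$ for the scale $u$ is
\[
  g_u(j)=\begin{cases}\min\{2d,\ \lambda/r_u(j)\}&\text{if $u\in\Win(W)$ and $r_u(j)\le W$},\\ 0&\text{otherwise.}\end{cases}
\]
A job keeps the boosts that it had when it started.
If $j_1,\dots,j_k$ are the running jobs in the order in which they started, the \emph{evidence} for $u$ is
\[
  \beta_u=\prod_{p=1}^k\Bigl(1+\frac{g_u(j_p)}{m-p+1}\Bigr).
\]
The \emph{score} of an unstarted job $j$ is $\sum_u\beta_ug_u(j)$.

\paragraph{Frozen jobs.}
For every job and every level there is an independent coin that shows heads with probability $(1-1/n)/2$.
At the first decision of level $W$, we \emph{freeze} for this level each unstarted job with $w_j\le\lambda$ whose coin for $W$ shows heads.
If these jobs weigh more than $(1-1/(2n))W$, the freezing is \emph{cancelled}, and no job is frozen for this level.

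\paragraph{The rules.}
A decision at time $t$ and level $W$ holds the following jobs.
\begin{enumerate}[(R1)]
\item All jobs with $w_j\le W/N^2$.
\item The sets $R(u,\lambda)$, $M(u,W)$ and $M(u,W/2)$, for every scale $u$ with $t/(2L)\le u\le t$.
\item If $m\le d^3$: all jobs whose score exceeds $d/(3n)$.
\item If $m\le d^3$: all jobs that are frozen for the level $W$.
\item If $m>d^3$: the sets $\Res(W')$ for all levels $W'\le W$.
\end{enumerate}
The set $\Res(W)$ is defined in Section~\ref{sec:many}.
It depends only on the instance and weighs at most $25n\lambda$, so it is empty for small levels.
Each rule can be evaluated by sorting the jobs polynomially many times.

\begin{lemma}\label{lem:evidence}
If $m\le d^3$, then $\sum_u(\beta_u-1)\le d$ at all times, where the sum is over all scales.
\end{lemma}

\begin{proof}
Let $j_1,\dots,j_k$ be the running jobs.
Telescoping gives
\[
  \beta_u-1=\sum_{p=1}^k\frac{g_u(j_p)}{m-p+1}\prod_{p'<p}\Bigl(1+\frac{g_u(j_{p'})}{m-p'+1}\Bigr).
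\]
When $j_p$ started, the jobs $j_1,\dots,j_{p-1}$ were running, and their positions among the running jobs were at least their present positions.
So the product is at most the evidence for $u$ just before $j_p$ started.
The score of $j_p$ was then at most $d/(3n)$.
Summing over $u$ gives
\[
  \sum_u(\beta_u-1)\le\frac d{3n}\sum_{p=1}^m\frac1{m-p+1}\le\frac{d\,(1+3\ln d)}{3n}\le d. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:nonidle}
The jobs held at level $W$ weigh at most~$W$.
Hence the policy is well defined and non-idling.
\end{lemma}

\begin{proof}
Rule (R1) holds weight at most $W/N$.
Rule (R2) involves at most $n$ scales and holds weight at most $7n\lambda$.
Rule (R5) holds weight at most $50n\lambda$.

For (R3), fix $u\in\Win(W)$ and consider $\sum_jw_jg_u(j)$.
By Lemma~\ref{lem:rank}(a), the jobs of rank at most $\lambda/(2d)$ contribute at most $4\lambda$.
Each of the at most $2n-2$ larger ranks up to $W$ contributes at most $2\lambda$.
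So the sum is at most $4n\lambda$.
By Lemma~\ref{lem:evidence}, the evidence in the window sums to at most $2d$.
The weighted sum of the scores is therefore at most $8dn\lambda$, and (R3) holds weight at most $24n^2\lambda$.

Since $\lambda\le W/n^4$, these rules together hold weight at most $W/(2n)$.
Rule (R4) holds weight at most $(1-1/(2n))W$.
\end{proof}

\section{From the cost to stalls}\label{sec:stalls}

From now on $A(t)$ is the weight of the jobs that our policy has not started by time~$t$.
Call a level \emph{possible} if some decision can have it.
If $j$ is the heaviest unstarted job, the unstarted weight lies in $[w_j,Nw_j]$.
So there are at most $N(\log N+2)\le N^2$ possible levels.

For a scale $u$ and a possible level $W$, let $T=Lu$.
The pair $(u,W)$ \emph{stalls} if
\[
  A(T)\le4W\qquad\text{and}\qquad W<A(2T)\le2W .
\]
In a stall, all machines are busy until time $2T$.
All jobs started by then are started at levels at least $W$, and those started in $(T,2T]$ are started at level $W$ or $2W$.
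The pair is \emph{relevant} if $N^{-3}P\le uW\le N^8P$.

\begin{lemma}\label{lem:stalls}
The cost of the policy is at most
\[
  P+8L\Bigl(P+\sum_{(u,W)\text{ relevant}}uW\Pr[(u,W)\text{ stalls}]\Bigr).
\]
\end{lemma}

\begin{proof}
The cost is $P+\E\int_0^\infty A(t)\,dt$.
For a scale $T$, let $W_T$ be the level with $W_T<A(T)\le2W_T$, or $0$ if $A(T)=0$.
The sum $\Sigma=\sum_TTW_T$ is finite, and the integral is at most $2\Sigma$.
For each $T$, either $(T/L,W_{2T})$ stalls or $W_{2T}\le W_T/4$.
Hence
\[
  \Sigma=\sum_T2TW_{2T}\le2L\sum_{(u,W)\text{ stalls}}uW+\Sigma/2 .
\]
So the integral is at most $8L$ times the sum of $uW$ over the stalls.

For each possible level, the pairs with $uW<N^{-3}P$ contribute at most $2N^{-3}P$ to this sum.
Now let $uW>N^8P$.
By (R1), the jobs started by time $T$ in a stall have $w_j>W/N^2$, and the means of all such jobs sum to at most $N^2P/W$.
Let $\xi_j=\min\{X_j/T,1\}$ for these jobs.
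At least two machines are busy until time $T$, so $\sum_j\xi_j\ge2$ and therefore $\sum_{i\ne j}\xi_i\xi_j\ge2$.
By independence and Markov's inequality, the stall has probability at most $(N^2P/(uW))^2$.
For each possible level, these pairs thus contribute at most $2N^{-4}P$ in expectation.
Summing over the at most $N^2$ possible levels gives at most~$P$.
\end{proof}

\subsection{Volume as additional hits}

Fix a pair $(u,W)$ and write $x=x(u,W)$ and $\rho=\rho(u,W)$.
Hits are hits for $u$, and $I$ is the set of all hits, whether or not they have started.
Let $Z$ be the number of hits started by time $2T$, and let $K=(m-Z)_+$.
Let $V$ be the total size of the non-hits $j\notin M(u,W)$ with $w_j\le\lambda$ that are started at levels at most $2W$.

\begin{lemma}\label{lem:volume}
\begin{enumerate}[(a)]
\item If $(u,W)$ stalls, then $V\ge KLu/2$.
\item For every integer $k\ge0$, \ $\Pr[V\ge kLu/4\mid I]^{1/2}\le2\Pr[\Pois(x/2)\ge k]$.
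\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume $K\ge1$.
At least $K$ machines start no hit by time $2T$.
During $[T+u,2T]$ they process non-hits started in $(T,2T]$, whose total size is therefore at least $K(L-1)u$.
By (R2), none of these jobs lies in $M(u,W)$.
Fewer than $4\Lambda$ of them are heavier than $\lambda$, and those have total size at most $4\Lambda u$.
So $V\ge K(L-1)u-4\Lambda u\ge KLu/2$.

(b) The claim is trivial if $k\le x/2$, so let $k>x/2$.
Condition on $I$, on the sizes of the hits, and on the coins.
The sizes of the other jobs are then independent, lie in $[0,u]$, and have means $v_j(u)$.
Whether a non-hit is counted in $V$ is decided before its size is seen.
The counted jobs weigh at most $4W$, so the sum of their means is always at most $\mu u$, where $\mu=4W\rho/u$.
Revealing the sizes in the order of the starts gives $\E[e^{\theta V/u}]\le\exp((e^\theta-1)\mu)$ for $\theta\ge0$.
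Hence $\Pr[V/u\ge\alpha]\le(e\mu/\alpha)^\alpha$ for $\alpha\ge\mu$.
For $\alpha=kL/4$, the choice of $L$ gives $e\mu/\alpha\le x/(2ek)<1/e$.
So the probability is at most $(x/(2ek))^{2k}$.
Finally, $\Pr[\Pois(x/2)\ge k]\ge e^{-x/2}(x/2)^k/k!\ge(x/(2ek))^k$.
\end{proof}

\subsection{Charging to the optimum}

We will bound the probability of a stall in terms of
\[
  \Psi(u,W)=\sum_{W/D\le\omega\le\lambda}\omega\Bigl(Q\bigl(H(u,\omega)+x(u,W)\bigr)+\Pr[U(u)>\omega]+N^{-14}\Bigr),
\]
where $\omega$ ranges over levels.
The next lemma shows that the optimum pays for these terms.

\begin{lemma}\label{lem:charge}
$\sum_W\sum_{u\in\Win(W)}u\,\Psi(u,W)\le Cn^2\cdot\OPT$, where $W$ ranges over the possible levels.
\end{lemma}

\begin{proof}
Fix $u$, $W$ and a level $\omega\in[W/D,\lambda]$, and write $H=H(u,\omega)$ and $x=x(u,W)$.
Let $\bar s=\lceil15\log N\rceil$.
For $s\ge0$, let $t_s=2^{-s}u$ and let $\omega_s$ be the largest level that is at most $\omega/(16(s+1)^2)$.
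We will show that
\begin{equation}\label{eq:decomp}
  Q(H+x)\le N^{-14}+C\,b(u,\omega)+C\sum_{s=0}^{\bar s-1}2^{-1.26s}\Bigl(b(t_{s+1},\omega_s/4)+b(t_{s+1},\omega_{s+1})\Bigr).
\end{equation}

This implies the lemma.
Fix the ratio $W/\omega$, for which there are at most $2n$ choices.
Multiply~\eqref{eq:decomp} by $u\omega$ and sum over $(u,W)$.
For fixed $s$, each pair $(t,\omega')$ occurs at most twice as an argument of $b$, and then $u\omega\le C2^s(s+2)^2\,t\omega'$.
Since $\sum_s2^{-0.26s}(s+2)^2$ converges, Lemma~\ref{lem:bench} bounds the total by $Cn\cdot\OPT$.
The same lemma covers the terms $\Pr[U(u)>\omega]$.
There are at most $N^2d$ pairs $(u,W)$, each with $uW\le N^{10}P$, so all terms $N^{-14}$ together contribute at most~$P$.

\emph{Trivial cases.}
By Lemma~\ref{lem:block}, $Q(H)\le b(u,\omega)$.
So~\eqref{eq:decomp} holds if $x=0$, and by Lemma~\ref{lem:tail}(a) it holds if $H\ge m-\frac43\sqrt m$.
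It also holds if $(t_2,\omega_2)$ is saturated.
Assume that none of these occurs, and let $\kappa=m-H>1$.
The set $M=M(u,W)$ then has weight in $[\lambda,2\lambda)$, and its jobs satisfy $v_j(u)\ge\rho w_j>0$.

\emph{Removing exceptional jobs.}
Let $s^*\le\bar s$ be maximal such that none of the pairs $(t_s,\omega_s)$ with $2\le s\le s^*$ is saturated.
For these $s$ we have $w(M)\le64D(\bar s+1)^2\omega_s\le D^3\omega_s$, and $k(t_s,\omega_s)\le\kappa$ by Lemma~\ref{lem:rank}(c).
So there is a set $Y_s$ with
\[
  w(Y_s)\le\omega_s\qquad\text{and}\qquad v(M\setminus Y_s,t_s)\le64\,t_s\kappa .
\]
For $0\le s<s^*$, let $Y'_s=R(t_{s+1},\omega_s/4)$, which weighs less than $\omega_s$.
Obtain $M^\circ$ from $M$ by deleting all sets $Y_s$ and $Y_s'$.
They weigh at most $2\sum_s\omega_s\le\lambda/2$, so $v(M^\circ,u)\ge\lambda\rho/2$.

\emph{Splitting the volume by size.}
Let
\[
  c_s=\sum_{j\in M^\circ}\Pr[t_{s+1}<X_j\le t_s\mid X_j\le u],\qquad
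  \nu_s=\sum_{j\in M^\circ}\E\bigl[X_j\mathbf 1[X_j\le t_s]\bigm| X_j\le u\bigr].
\]
The term of $j$ in $c_s$ is at most $h_j(t_{s+1})-h_j(u)$, because $1-p\le-\ln p$.
For $s<s^*$, Lemma~\ref{lem:rank}(b) therefore gives $H(t_{s+1},\omega_s/4)\ge h(J\setminus Y'_s,u)+c_s\ge H+c_s$.
By Lemma~\ref{lem:block},
\begin{equation}\label{eq:class}
  Q(H+c_s)\le b(t_{s+1},\omega_s/4).
\end{equation}
If $c_0\ge\kappa$ or $c_1\ge\kappa$, the left side is at least $1/2$ for that $s$, and~\eqref{eq:decomp} holds.
Assume otherwise.
For $2\le s\le s^*$ we have $t_{s+1}c_s\le\nu_s\le v(M^\circ,t_s)\le64\,t_s\kappa$.
Hence $c_s\le128\kappa$ for all $s<s^*$.

Let $y_s=c_s/512$ for $s<s^*$.
Let $y_{s^*}=\kappa/4$ if $s^*<\bar s$, and $y_{s^*}=0$ otherwise.
All these values are at most $\kappa/4$.
Since $\nu_{\bar s}\le Nt_{\bar s}\le N^{-14}u$,
\[
  \frac{\lambda\rho}2\le v(M^\circ,u)\le\sum_{s<s^*}t_sc_s+\nu_{s^*}\le512\sum_{s\le s^*}t_sy_s+N^{-14}u .
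\]
So $x\le2^{-7}\sum_s2^{-s}y_s+N^{-14}$.
Choose $s$ to maximize $2^{-0.9s}y_s$.
As $\sum_{s\ge0}2^{-0.1s}<16$, we get $x\le\theta y_s+N^{-14}$ with $\theta=2^{-0.9s}/8$.
Lemma~\ref{lem:tail}(a) and~(b) yield
\[
  Q(H+x)\le N^{-14}+C\,Q(H)+C\,2^{-1.26s}Q(H+y_s).
\]
If $s<s^*$, the last term is covered by~\eqref{eq:class}.
If $s=s^*<\bar s$, the pair $(t_{s+1},\omega_{s+1})$ is saturated and $b(t_{s+1},\omega_{s+1})\ge1$.
If $s=\bar s$, then $y_s=0$.
This proves~\eqref{eq:decomp}.
\end{proof}

\section{Few machines}\label{sec:few}

In this section $m\le d^3$.
We fix a relevant pair $(u,W)$ and keep the notation $T$, $I$, $Z$, $K$, $V$ and $x$ of Section~\ref{sec:stalls}.
Let $\omega^*=W/\Lambda^2$.
A hit is a \emph{target} if $r_u(j)\le\omega^*$, and \emph{ordinary} otherwise.
The \emph{depth} of a job is
\[
  \delta(j)=\max\{0,\ \log(\omega^*/r_u(j))\}.
\]
A hit is \emph{heavy} if $w_j>\lambda$.

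\begin{lemma}\label{lem:static}
Suppose a job $j$ with $r_u(j)\le W$ is started at a level $W'\ge W$.
Then $r_u(j)>W'/D$, and the boost that it keeps is $g_u(j)=W'/(\Lambda r_u(j))$.
\end{lemma}

\begin{proof}
We have $w_j\le r_u(j)\le W$, so (R1) gives $W'<N^2W$.
Hence $u\in\Win(W')$.
Since $\beta_u\ge1$, rule (R3) gives $g_u(j)\le d/(3n)<2d$.
So $g_u(j)=W'/(\Lambda r_u(j))$, and $r_u(j)>W'/(2d\Lambda)\ge W'/D$.
\end{proof}

\subsection{Freezing keeps a share of the hits}

For $0\le\ell<2n$, let $G_\ell$ be the set of ordinary hits that are not started at a level above $2^\ell W$.
Let $e_\ell$ be the number of jobs in $G_\ell$ whose coins for the levels $W,2W,\dots,2^\ell W$ all show heads.
The coins are \emph{bad} if, for some $\ell$ in this range, the freezing at level $2^\ell W$ is cancelled or
\[
  |G_\ell|>1280\cdot2^\ell(e_\ell+n).
\]

\begin{lemma}\label{lem:coins}
For any fixed sizes of the jobs, the coins are bad with probability at most $D^{-2}$.
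\end{lemma}

\begin{proof}
Condition on the coins of the levels above $W'=2^\ell W$.
They determine $G_\ell$ and the set of unstarted jobs at the first decision of level $W'$, if there is one.

The weight to be frozen at that decision has mean at most $(1-1/n)W'$.
The squared weights of the candidates sum to at most $2W'^2/\Lambda$.
By Hoeffding's inequality, the freezing is cancelled with probability at most $e^{-\Lambda/(4n^2)}\le e^{-n^2/4}$.

The variable $e_\ell$ is binomial.
Since $(1-1/n)^{2n}\ge1/16$, its mean $\mu$ is at least $2^{-\ell}|G_\ell|/32$.
The displayed inequality thus implies $\mu>40n$ and $e_\ell<\mu/2$, which has probability at most $e^{-\mu/8}\le e^{-5n}$.
Finally, $2n(e^{-n^2/4}+e^{-5n})\le2^{-4n}$.
\end{proof}

\subsection{The hits in a stall have small total depth}

\begin{lemma}\label{lem:depth}
Suppose $(u,W)$ stalls, no hit is heavy, and the coins are not bad.
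Then $I$ contains at least $m-2K$ hits whose depths sum to at most~$n$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the number of targets started by time $2T$, and let $Z_1$ be the number of ordinary hits not started by time $2T$.
Put
\[
  \sigma=K+Z_0+Z_1+n .
\]
The jobs counted by $e_\ell$ are frozen at every level from $2^\ell W$ down to $W$ at which a decision is made.
So they are not started by time $2T$, and $e_\ell\le Z_1$.

Between times $u$ and $2T$, rule (R2) holds all targets.
The $Z_0$ started targets are therefore started before time~$u$.
If $Z_0=0$, the $Z\ge m-K$ started hits have depth $0$ and we are done.
Otherwise let $j_1,\dots,j_k$ be the hits in the order of their starts, up to the last of these targets.
All of them are running just after $j_k$ starts, and $j_p$ has position at least $p$ among the running jobs.
By Lemma~\ref{lem:evidence},
\begin{equation}\label{eq:product}
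  \prod_{p=1}^k\Bigl(1+\frac{g_u(j_p)}{m-p+1}\Bigr)\le\beta_u\le d+1\le2^n .
\end{equation}

Consider a target $j_p$, and let $2^\ell W$ be the level at which it starts.
By Lemma~\ref{lem:static}, $\ell<2n$ and $g_u(j_p)=2^\ell\Lambda\,2^{\delta(j_p)}$.
Each of the $Z-p+1$ hits started from $j_p$ on until time $2T$ is a target or belongs to $G_\ell$.
Hence
\[
  m-p+1\le K+Z_0+|G_\ell|\le1280\cdot2^\ell\sigma .
\]
Since $\Lambda\ge12800\,n$, the factor of $j_p$ in~\eqref{eq:product} is at least
\[
  1+\frac{10n}{\sigma}\,2^{\delta(j_p)} .
\]

If $\sigma\le10n$, then~\eqref{eq:product} shows that the depths of the started targets sum to at most~$n$.
So the $Z\ge m-K$ started hits are as required.

If $\sigma>10n$, the factor of every started target is at least $1+10n/\sigma\ge2^{10n/\sigma}$.
Now~\eqref{eq:product} gives $Z_0\le\sigma/10$, so $K+Z_1=\sigma-Z_0-n\ge Z_0$.
The number of ordinary hits is then $Z-Z_0+Z_1\ge Z-K\ge m-2K$, and they all have depth~$0$.
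\end{proof}

\subsection{The probability of a stall}

\begin{lemma}\label{lem:few}
For every integer $a$ with $1\le a\le n/2$,
\[
  W\Pr[(u,W)\text{ stalls}]\le C\Lambda^2\,2^{n/m}\,2^a\,(8n^2)^{\min\{m,\,n/a\}}\,\Psi(u,W).
\]
\end{lemma}

\begin{proof}
We split the stall into three events.

\emph{Some hit is heavy.}
By Lemma~\ref{lem:block}, this has probability at most $\Pr[U(u)>\lambda]\le\Psi(u,W)/\lambda$.
It contributes at most $\Lambda\Psi(u,W)$ to the left side.

\emph{The coins are bad.}
Let $k'=(m-|I\setminus R(u,W/D)|)_+$, which depends only on~$I$.
By Lemma~\ref{lem:static}, no job of $R(u,W/D)$ is started by time $2T$ in a stall.
So $k'\le K$, and $V\ge k'Lu/4$ by Lemma~\ref{lem:volume}(a).
Given $I$, the Cauchy--Schwarz inequality and Lemmas~\ref{lem:coins} and~\ref{lem:volume}(b) bound the probability of a stall with bad coins by $(2/D)\Pr[\Pois(x)\ge k']$.
The average over $I$ is at most $(2/D)\,Q(H(u,W/D)+x)$.
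This event contributes at most $2\Psi(u,W)$.

\emph{Neither occurs.}
Let $k$ be the least nonnegative integer such that $I$ contains $m-k$ hits of total depth at most~$n$.
It depends only on $I$, and $k\le2K$ by Lemma~\ref{lem:depth}.
By Lemma~\ref{lem:volume}, this event has probability at most $2\Pr[\Pois(x)\ge k]$, where the Poisson variable is independent of~$I$.

Let $q=\lfloor n/a\rfloor$.
Regard a hit $j$ as a point of class $\lfloor\delta(j)/a\rfloor$, discard the classes above $q$, and add $\Pois(x)$ further points of class~$0$.
If their number is at least $k$, then there are $m$ points whose classes sum to at most~$q$.
This event is monotone in the numbers of points, so we may replace the hits of each class by a dominating Poisson variable.
A job of class at most $i$ has rank greater than
\[
  \omega^{(i)}=2^{-(i+1)a}\omega^* .
\]
So in Lemma~\ref{lem:select} we have $z_i\le H(u,\omega^{(i)})+x$.
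The levels $\omega^{(i)}$ lie in $[W/D,\lambda]$, because $\Lambda^22^{n+a}\le D$.
Moreover $2^{-ai}W=\Lambda^22^a\omega^{(i)}$.
The quantity $B$ of that lemma therefore satisfies $WB\le\Lambda^22^a\Psi(u,W)$, and the claim follows.
\end{proof}

\section{Many machines}\label{sec:many}

In this section $m>d^3$.
We first define the set $\Res(W)$ of rule (R5).
Let $\lambda'=\lambda/2^n$.

A \emph{threshold} is a power of two $\tau$ with $\sqrt m/(2d)<\tau\lambda\le D^2\sqrt m$.
There are at most $5n+1$ thresholds.
The smallest satisfies $\tau_{\min}\lambda\le\sqrt m/d$, and the largest satisfies $\tau_{\max}\lambda>D^2\sqrt m/2$.
For $u\in\Win(W)$, let
\[
  E(u,\tau)=\{j:\ w_j\le\lambda,\ h_j(u)\ge\tau w_j\}.
\]
For fixed $\tau$ these sets shrink as $u$ grows.
So their union can be listed in such a way that each of them is a prefix.
Let $E_\tau$ be the shortest prefix of weight at least $2\lambda$, or the whole list if there is none.
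If $w(E(u,\tau))\le2\lambda$, then $E(u,\tau)\subseteq E_\tau$.
Otherwise $E_\tau\subseteq E(u,\tau)$ and $w(E_\tau)\ge2\lambda$.

A scale $u\in\Win(W)$ is \emph{dense} if $w(E(u,\tau_{\max}))>2\lambda$.
It is \emph{critical} if it is dense and
\[
  H(u,\lambda')+x(u,W)/2\ge m-d\sqrt m .
\]
The set $\Res(W)$ is the union of
\begin{itemize}
\item the sets $R(u,\lambda')$ for all $u\in\Win(W)$;
\item the sets $E_\tau$ for all thresholds $\tau$;
\item the sets $R(u,\lambda)$ for the $2n$ largest critical scales $u$, or for all of them if there are fewer.
\end{itemize}
Its weight is at most $2\lambda+3(5n+1)\lambda+8n\lambda\le25n\lambda$.

\begin{lemma}\label{lem:sparse}
If $u\in\Win(W)$ is not dense, then $h(J\setminus\Res(W),u)\le H(u,\lambda/4)+\sqrt m/d$.
\end{lemma}

\begin{proof}
Write $\Res=\Res(W)$, and let $Y=R(u,\lambda/4)$, which weighs less than~$\lambda$.
It suffices to show that $h(Y\setminus\Res,u)\le h(\Res\setminus Y,u)+\sqrt m/d$.
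Let $\tau$ be the smallest threshold with $w(E(u,\tau))\le2\lambda$.
Then $E(u,\tau)\subseteq\Res$, so
\[
  h(Y\setminus\Res,u)\le\tau\,w(Y\setminus\Res).
\]
If $\tau=\tau_{\min}$, this is at most $\sqrt m/d$.
Otherwise $E_{\tau/2}$ is a subset of $E(u,\tau/2)$ of weight at least $2\lambda$.
Hence $w(E_{\tau/2}\setminus Y)\ge2\lambda-w(Y\cap\Res)\ge2w(Y\setminus\Res)$, and $h(\Res\setminus Y,u)\ge\tau\,w(Y\setminus\Res)$.
\end{proof}

\begin{lemma}\label{lem:critical}
If $u$ is critical, then $\Psi(u,W)\ge W/(2D)$.
\end{lemma}

\begin{proof}
The levels $\lambda'$, $\lambda'/4$ and $\lambda'/8$ lie in $[W/D,\lambda]$.
It suffices to show that one of them has a term of at least $1/2$ in the definition of~$\Psi$.
If $x(u,W)\ge2d\sqrt m$, then $H(u,\lambda')+x(u,W)\ge m$ and we are done.
So assume $H(u,\lambda')\ge m-2d\sqrt m$.
Note that $\tau_{\max}\lambda'/4\ge2d\sqrt m$.

If a job of $E(u,\tau_{\max})$ is heavier than $\lambda'/4$, its hazard is at least~$1$.
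Then $\Pr[U(u)>\lambda'/4]\ge1/2$ by Lemma~\ref{lem:block}.
Otherwise let $Y_0=R(u,\lambda'/8)$, which weighs less than $\lambda'/2$.
Since $u$ is dense, $E(u,\tau_{\max})\setminus Y_0$ has a subset $Y$ of weight between $\lambda'/4$ and $\lambda'/2$.
By Lemma~\ref{lem:rank}(b),
\[
  H(u,\lambda'/8)=h\bigl(J\setminus(Y_0\cup Y),u\bigr)+h(Y,u)\ge H(u,\lambda')+2d\sqrt m\ge m. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:many}
For every possible level $W$,
\[
  \sum_{u\in\Win(W)}uW\Pr[(u,W)\text{ stalls}]\le C\Lambda\sum_{u\in\Win(W)}u\,\Psi(u,W).
\]
\end{lemma}

\begin{proof}
Fix $u$, and let $x=x(u,W)$ and $z=h(J\setminus\Res(W),u)$.
By (R5), no job of $\Res(W)$ is started by time $2T$ in a stall.
So $K\ge(m-|I\setminus\Res(W)|)_+$, and Lemma~\ref{lem:volume} gives
\[
  \Pr[(u,W)\text{ stalls}]\le2\,Q(z+x/2).
\]
We bound the right side in three cases.
\begin{itemize}
\item If $u$ is not dense, Lemmas~\ref{lem:sparse} and~\ref{lem:tail}(c) give $Q(z+x/2)\le C\,Q(H(u,\lambda/4)+x)+N^{-14}$.
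\item If $u$ is dense but not critical, then $z+x/2\le m-d\sqrt m$, and $Q(z+x/2)\le e^{-d^2/2}\le N^{-14}$.
\item If $u$ is among the $2n$ largest critical scales, then $z\le H(u,\lambda)$.
\end{itemize}
In each case $W\Pr[(u,W)\text{ stalls}]\le C\Lambda\Psi(u,W)$.
The remaining scales are critical and at most $u^*/D$, where $u^*$ is the largest critical scale.
By Lemma~\ref{lem:critical}, they contribute at most $2u^*W/D\le4u^*\Psi(u^*,W)$ in total.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:ends}}\label{sec:final}

By Lemma~\ref{lem:nonidle} the policy is non-idling, and each of its decisions takes polynomial time.
Recall that $P\le\OPT$, that $L$ and $\Lambda$ are $O(n^4)$, and that $n=\log\log N+O(1)$.

Let $m>d^3$.
The policy then uses no coins.
Lemmas~\ref{lem:stalls}, \ref{lem:many} and~\ref{lem:charge} bound its cost by
\[
  C\,L\Lambda n^2\cdot\OPT=O(n^{10})\cdot\OPT .
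\]
This proves the second statement of Theorem~\ref{thm:ends}, and it is within the other two bounds.

Let $m\le d^3$.
Lemmas~\ref{lem:stalls}, \ref{lem:few} and~\ref{lem:charge} bound the cost by
\[
  O(n^{14})\cdot2^{n/m}\cdot2^a\,(8n^2)^{\min\{m,\,n/a\}}\cdot\OPT
\]
for every integer $a$ with $1\le a\le n/2$.
The policy does not depend on~$a$.
Since $2^n<4d$, we have $2^{n/m}=O((\log N)^{1/m})$.
For $a=\lceil\sqrt{n\log n}\rceil$ the other factors are $2^{O(\sqrt{n\log n})}$, which proves Theorem~\ref{thm:main}.
For $a=1$ they are $n^{O(m)}$, which proves the first statement of Theorem~\ref{thm:ends}.
\qed

\section{Open problems}\label{sec:open}

Our weakest guarantee is the one for two machines, and the main question is whether its exponent $1/2$ can be lowered.
The blocking bound of Lemma~\ref{lem:block} treats each scale separately, as if the optimal policy knew in advance at which scale the machines will be blocked.
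A ratio such as $(\log\log N)^{O(1)}$ on two machines may require a lower bound that charges the optimal policy for learning this scale.

Two smaller questions concern the policy itself.
One is whether the factor $(\log N)^{o(1)}$ in Theorem~\ref{thm:main} can be replaced by a fixed power of $\log\log N$ for all~$m$.
The other is whether the random freezing can be replaced by a deterministic rule.

Finally, our methods lose more than a constant factor even for Bernoulli jobs.
They do not address the question of~\cite{Hwa26} whether that case has a polynomial-time approximation scheme.

\end{document}
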